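\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\co}{co}
\DeclareMathOperator{\Lim}{Lim}

\begin{document}

\title{An equivalent norm on $c_0$ with the fixed point property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{46B03, 46B20, 47H09, 47H10. Key words: nonexpansive maps, fixed point property, renorming, $c_0$.}

\begin{abstract}
We show that $c_0$ can be equivalently renormed, with arbitrarily small distortion, so that every nonexpansive self-map of a nonempty closed, bounded and convex subset has a fixed point. This solves the renorming problem for $c_0$, left open after Lin's theorem for $\ell_1$, and gives a nonreflexive Banach space with the fixed point property and no copy of $\ell_1$.
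\end{abstract}

\maketitle

\section{Introduction}

The relation between fixed points of nonexpansive maps and the isomorphic structure of a Banach space is one of the oldest topics in metric fixed point theory. For example, Dom\'{\i}nguez Benavides \cite{DB} proved that every reflexive space can be renormed to have the fixed point property, and the recent preprint \cite{OAI} obtains this property for every norm on a reflexive space. Reflexivity is not necessary, since Lin \cite{Lin} found an equivalent norm on $\ell_1$ with the fixed point property. His method was later extended to other spaces containing $\ell_1$, see \cite{HJ}.

A map $T:C\to C$, defined on a subset of a Banach space $X$, is \emph{nonexpansive} if $\|Tx-Ty\|\le\|x-y\|$ for all $x,y\in C$. The space $X$ has the \emph{fixed point property} (FPP) if every such map has a fixed point whenever $C$ is nonempty, closed, bounded and convex. If this is required only for weakly compact convex sets, then $X$ has the \emph{weak FPP}.

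Both $\ell_1$ and $c_0$ fail the FPP in their usual norms, and the problem of whether they can be renormed to have it has been studied since the nineties, see the survey \cite{DLT3}. For $c_0$, most of the known results are negative. Dowling, Lennard and Turett \cite{DLT1,DLT3} proved that a space containing an asymptotically isometric copy of $c_0$ fails the FPP, and that neither $\ell_\infty$ nor $c_0(\Gamma)$, for uncountable $\Gamma$, can be renormed to have it. Some renormings of $c_0$ contain no such copy \cite{DJLT}, but a wider class of norms was excluded in \cite{ACM}. Moreover, every renorming of $c_0$ fails the fixed point property for asymptotically nonexpansive maps \cite{DLT2}.

The positive results that we know of restrict either the sets or the maps. Maurey \cite{Mau} proved that $c_0$ has the weak FPP, and the recent preprint \cite{W} extends this to all its equivalent norms. Affine maps are considered in \cite{NM}.

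The aim of this note is to solve the problem with no restriction on the sets or on the maps. We prove in Theorem~\ref{main} that, for every $\eta>0$, there is a norm on $c_0$ which is $(1+\eta)$-equivalent to the usual one and has the FPP. As far as we know, this is the first nonreflexive space with the FPP which does not contain $\ell_1$. The proof is self-contained. In particular, it does not use \cite{Mau}, \cite{OAI} or \cite{W}.

The construction resembles one in the work of Becerra Guerrero, L\'opez-P\'erez and Rueda Zoca on diameter two properties \cite{BLR}. They start from a Poulsen type subset of $c_0$, due to Argyros, Odell and Rosenthal \cite{AOR}, in which each member of a dense sequence is given coordinates of its own. Then they use an additional direction to place that set in a face of a new unit ball, which inherits its geometry. Their estimates depend on two features of $c_0$: a perturbation in unused coordinates does not increase the norm, and an average of disjoint perturbations is small.

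Our construction has two similar steps, and we use the same two features. First we build a norm $N$ in which each member of a dense sequence of functionals is given a scale of its own. Then we place the unit ball of $N$ in a ``face at infinity'' of a second norm, in the sense that
$$\lim_n\|y+e_n\|=1\quad\Longleftrightarrow\quad N(y)\le1\qquad(y\in c_0).$$
A nonexpansive map without fixed points has to preserve certain distances in the limit. The face then forces an extension of the map to be nonexpansive for $N$ on a suitable set, and the shape of $N$ forces a limit of that extension to move points along straight lines. This produces orbits of arbitrarily small diameter.

Some other ingredients have precedents. A series over a dense sequence of functionals with rapidly decreasing weights appears, for a different purpose, in Read's norm on $c_0$ \cite{Read}. Lemma~\ref{rigid}(a) plays the role of Opial's condition \cite{Op}. The maximal family in Lemma~\ref{good} replaces the minimal invariant sets of the classical theory \cite{GK}, and the final reduction to invariant sets of small diameter is standard, see \cite{Lin}.

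We now fix some notation. All spaces are real. We regard $c_0$ as a subspace of $\ell_\infty=\ell_1^*$, with the sup norm $\|\cdot\|_\infty$. On bounded subsets of $\ell_\infty$ the weak-star topology $w^*$ is the metrizable topology of coordinatewise convergence. We write $P_m$ for the projection onto the first $m$ coordinates, $P_0=0$, $R_m=I-P_m$ and
$$d(w)=\lim_m\|R_mw\|_\infty\qquad(w\in\ell_\infty).$$
Thus $d$ is a seminorm with kernel $c_0$, and $d\le\|\cdot\|_\infty$. We fix a free ultrafilter $\mathcal U$ on $\mathbb N$. Limits of vectors along $\mathcal U$ are always $w^*$-limits.

Finally, we recall some elementary facts (see \cite{GK}). Let $T$ be a nonexpansive self-map of a nonempty closed, bounded and convex set $C$. By an \emph{invariant set} we mean a nonempty closed convex set $D\subset C$ with $T(D)\subset D$. A sequence $\{x_k\}$ in $C$ is an \emph{approximate fixed point sequence} (afps) if $\|Tx_k-x_k\|\to0$. In that case, every nonempty set of the form
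$$\{y\in C:\limsup_k\|y-x_k\|\le\rho\}$$
is invariant. By the contraction principle, the equation
\begin{equation}\label{resolvent}
J_ny=\tfrac1n\,y+(1-\tfrac1n)\,TJ_ny
\end{equation}
defines a nonexpansive map $J_n:C\to C$. It maps every invariant set into itself, and $\|TJ_ny-J_ny\|\le\diam(C)/n$ for all $y\in C$. Hence every invariant set contains an afps.

\section{Main results}

We begin with the auxiliary norm. Fix $0<\eta\le1$ and a sequence $\{f_j\}$ which is norm dense in $\eta B_{\ell_1}$, and put $c_j=2^{-j^2}$. For $w\in\ell_\infty$ and $s\ge0$ define
$$\psi(w,s)=\sum_{j=1}^\infty c_j\big(|f_j(w)|-c_js\big)^+,\qquad G(w,s)=s+\psi(w,s).$$
Both functions are even in $w$, and are subadditive and positively homogeneous in $(w,s)$. They are jointly continuous on bounded sets, when $\ell_\infty$ carries the $w^*$-topology. The function $\psi$ is nonincreasing in $s$, while $G$ is increasing in $s$ because $\sum_jc_j^2<1$. Therefore
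$$N(w)=G(w,\|w\|_\infty)$$
is a norm on $\ell_\infty$ whose unit ball is $w^*$-closed, and $\|w\|_\infty\le N(w)\le(1+\eta)\|w\|_\infty$.

The next lemma says that $\psi(w,s)$, for large $s$, determines the direction of $w$.

\begin{lemma}\label{rigid}
Let $w,w'\in\ell_\infty$ and $s\ge0$.
\begin{enumerate}
\item[(a)] If $\psi(w,s)=0$, then $w=0$. Consequently, a bounded sequence $\{w_i\}$ with $\psi(w_i,s)\to0$ is $w^*$-null.
\item[(b)] If $s>0$ and $\psi(w',ns)\le\psi(w,ns)$ for all large $n\in\mathbb N$, then $w'=cw$ for some $c\in[-1,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every $f\in\eta B_{\ell_1}$ is the limit of a subsequence of $\{f_j\}$. If $\psi(w,s)=0$, then $|f_j(w)|\le c_js$ for every $j$, so $f(w)=0$ for every $f\in\ell_1$. The second assertion in (a) follows by $w^*$-compactness.

To prove (b), put $n_j=2^{j^2-j}$, so that $c_jn_j=2^{-j}$ and $c_{j-1}n_j=2^{j-1}$. Let $u\in\ell_\infty$. For large $j$, the terms of index less than $j$ in the series defining $\psi(u,n_js)$ vanish. Since $\sum_{i>j}c_i/c_j\to0$, we get
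$$\frac{\psi(u,n_js)}{c_j}-|f_j(u)|\longrightarrow0.$$
Applying this to $w$ and $w'$, we obtain $|f(w')|\le|f(w)|$ for every $f\in\ell_1$, and (b) follows.
\end{proof}

The norm $N$ alone does not solve our problem. The following proposition is not needed later, but it shows why a second step is required.

\begin{proposition}\label{fails}
The space $(c_0,N)$ fails the FPP.
\end{proposition}

\begin{proof}
Let $C=\{x\in c_0:0\le x(n)\le1\text{ for all }n\}$ and $\mathbf 1=(1,1,\ldots)$. The function $r(x)=G(\mathbf 1-x,1)$ is continuous on $C$, and $r>1$ by Lemma~\ref{rigid}(a). By the $w^*$-continuity of $\psi$, there is a strictly decreasing null sequence $\{\varepsilon_k\}_{k\ge0}$ such that $\psi(w,1)<\varepsilon_k$ whenever $\|w\|_\infty\le1$ and $P_kw=0$. In particular,
\begin{equation}\label{tail}
N(w)\le(1+\varepsilon_k)\|w\|_\infty\qquad\text{if }P_kw=0.
\end{equation}
The set $\Omega_n=\{x\in C:r(x)\le1+\varepsilon_{n-1}\}$ contains every $x\in C$ whose first $n-1$ coordinates equal $1$. Let $\rho(x,y)$ be the infimum of $\int_\gamma ds/r$ over all polygonal paths $\gamma$ in $C$ from $x$ to $y$, where $ds$ is arc length for $N$. Define
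$$(Tx)(n)=\big(1-\rho(x,\Omega_n)\big)^+.$$

Let us see that $Tx\in C$. Take polygonal paths $\gamma_n$ from $x$ to points $y_n\in\Omega_n$, and let $z_n$ maximize $r$ on $\gamma_n$. By Lemma~\ref{rigid}(a), $\{y_n\}$ is $w^*$-convergent to $\mathbf 1$, and so $\|x-y_n\|_\infty\to1$. The length of $\gamma_n$ is at least
$$\|x-z_n\|_\infty+N(y_n-z_n)\ge G(y_n-z_n,\|x-y_n\|_\infty)=r(z_n)+o(1).$$
Hence $\liminf_n\rho(x,\Omega_n)\ge1$, and $Tx\in C$.

Given $x\in C$, take $k\ge1$ with $1+\varepsilon_k\le r(x)<1+\varepsilon_{k-1}$. Every $y\in C$ close enough to $x$ lies in $\Omega_k\subset\cdots\subset\Omega_1$, so $P_k(Tx-Ty)=0$. By \eqref{tail},
$$N(Tx-Ty)\le r(x)\rho(x,y)\le\frac{r(x)}{\min_{[x,y]}r}\,N(x-y).$$
Thus the pointwise Lipschitz constant of $T$ is at most $1$ at every point of the convex set $C$, and $T$ is nonexpansive for $N$. If $Tx=x$, then induction gives $x\in\Omega_n$ and $x(n)=1$ for every $n$, which is impossible in $c_0$.
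\end{proof}

We now place the unit ball of $N$ in a face at infinity of a new ball. As $N$ is a dual norm and $\ell_1$ is separable, there is a bounded sequence $\{g_k\}$ in $\ell_1$ with $N(w)=\sup_k|g_k(w)|$ for every $w\in\ell_\infty$. Define
\begin{equation}\label{norm}
F(w,s)=\sum_{k=1}^\infty2^{-k}\max\{s,|g_k(w)|\},\qquad\|w\|=F(w,\|w\|_\infty).
\end{equation}
Like $G$, the function $F$ is nondecreasing in $s$ and jointly continuous on bounded sets. Hence $\|\cdot\|$ is a $w^*$-lower semicontinuous norm on $\ell_\infty$, and
\begin{equation}\label{equiv}
\|w\|_\infty\le\|w\|\le N(w)\le(1+\eta)\|w\|_\infty.
\end{equation}
The basic property of $F$ is that
\begin{equation}\label{face}
F(w,s)\ge s,\quad\text{with equality if and only if }N(w)\le s.
\end{equation}
Also, if $\{w_i\}$ is bounded and $w^*$-convergent to $w$, and $\|w_i\|_\infty\to s$, then
\begin{equation}\label{limits}
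\|w_i\|\to F(w,s)\qquad\text{and}\qquad N(w_i)\to G(w,s).
\end{equation}
The same holds for limits along $\mathcal U$ and for iterated limits.

From now on, $C$ is a nonempty closed, bounded and convex subset of $c_0$. Diameters and nonexpansive maps refer to $\|\cdot\|$, unless $N$ is mentioned.

We need two formulas for limits of sup norms. We say that a bounded sequence $\{x_k\}$ in $c_0$ has \emph{profile} $(z,\alpha)$ if it is $w^*$-convergent to $z\in\ell_\infty$, the limit $\lim_k\|R_mx_k\|_\infty$ exists for every $m$, and these limits decrease to $\alpha$. Every bounded sequence has a subsequence with a profile, and always $\alpha\ge d(z)$. Splitting a vector by means of $P_m$ and $R_m$, and letting first $k\to\infty$ and then $m\to\infty$, we get
\begin{equation}\label{profile}
\lim_k\|u+tx_k\|_\infty=\max\{\|u+tz\|_\infty,|t|\alpha\}\qquad(u\in c_0,\ t\in\mathbb R).
\end{equation}
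The second formula is obtained by averaging disjoint perturbations.

\begin{lemma}\label{average}
Let $z$ be in the $w^*$-closure of $C$. Then there is a sequence $\{v_j\}$ in $C$, $w^*$-convergent to $z$, such that
\begin{equation}\label{aver}
\lim_j\|u+av_j+bz\|_\infty=\max\{\|u+(a+b)z\|_\infty,|b|\,d(z)\}
\end{equation}
for all $u\in c_0$ and $a,b\in\mathbb R$. In particular, $\|v_j-z\|_\infty$, $\|v_j-z\|$ and $N(v_j-z)$ converge to $d(z)$.
\end{lemma}

\begin{proof}
Put $M=\sup_{y\in C}\|y\|_\infty$ and fix $j$. Choose inductively $y_1,\ldots,y_j\in C$ and integers $j=m_0<m_1<\cdots<m_j$ such that
$$\|P_{m_{i-1}}(y_i-z)\|_\infty<1/j,\qquad\|R_{m_i}y_i\|_\infty<1/j.$$
Let $v_j=\frac1j\sum_{i=1}^jy_i$, and let $\rho_j(n)\in[0,1]$ be the proportion of indices $i\in\{1,\ldots,j\}$ with $n\le m_{i-1}$. For each $n$ there is at most one $i$ with $m_{i-1}<n\le m_i$, so
$$|v_j(n)-\rho_j(n)z(n)|\le(M+1)/j.$$
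Since $\rho_j(n)=1$ for $n\le j$, the sequence $\{v_j\}$ is $w^*$-convergent to $z$.

Up to an error of $|a|(M+1)/j$, the $n$-th coordinate of $u+av_j+bz$ equals that of $u+(a+b)z$ if $n\le j$, and has modulus at most
$$\|R_ju\|_\infty+\max\{|a+b|,|b|\}\,\|R_jz\|_\infty$$
if $n>j$. As $|a+b|\,d(z)\le\|u+(a+b)z\|_\infty$, this gives the upper estimate in \eqref{aver}. The lower estimate follows from $w^*$-lower semicontinuity and from $d(u+av_j+bz)=|b|\,d(z)$. The last assertion follows from \eqref{aver} and \eqref{limits}.
\end{proof}

The next lemma uses the face \eqref{face} to transfer nonexpansiveness from $\|\cdot\|$ to $N$.

\begin{lemma}\label{transfer}
Let $S:C\to C$ be nonexpansive, and let $\{x_k\}$ be an afps for $S$ with profile $(z,\alpha)$, where $\alpha>0$. Let $\{p_l\}$ and $\{q_l\}$ be sequences in $C$ with $w^*$-limits $p$ and $q$. Assume that the four numbers
$$N(p-z),\quad N(q-z),\quad\limsup_l\|p_l-z\|_\infty,\quad\limsup_l\|q_l-z\|_\infty$$
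are at most $\alpha$. Then
$$N\Big(\lim_{l,\mathcal U}Sp_l-\lim_{l,\mathcal U}Sq_l\Big)\le\max\Big\{N(p-q),\ \limsup_l\|p_l-q_l\|_\infty\Big\}.$$
\end{lemma}

\begin{proof}
Let $\delta$ be any number greater than the right-hand side. Fix $0<\mu<1$, and take $n\in\mathbb N$ so large that $\nu:=\delta/(2n\alpha)\le\mu$. Let $\{v_j\}$ be given by Lemma~\ref{average} for $z$. For $\theta\in[0,1]$ and $t\in[0,\mu]$ put $a_l(\theta)=(1-\theta)p_l+\theta q_l$ and
$$y(\theta,t)=(1-\mu)a_l(\theta)+(\mu-t)v_j+tx_k\in C.$$
This point depends on $l$, $j$ and $k$. We write $\Lim$ for the iterated limit $\lim_{l,\mathcal U}\lim_{j,\mathcal U}\lim_{k,\mathcal U}$, and we put $W(\theta,t)=\Lim Sy(\theta,t)$.

By \eqref{profile}, $\lim_k\|y(\theta,t)-x_k\|_\infty$ equals
$$\max\big\{\|(1-\mu)(a_l(\theta)-z)+(\mu-t)(v_j-z)\|_\infty,\ (1-t)\alpha\big\}.$$
Since $d(z)\le\alpha$, the hypotheses give $\Lim\|y(\theta,t)-x_k\|_\infty=(1-t)\alpha$. Moreover, the vector
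$$\Lim\,(y(\theta,t)-x_k)=(1-\mu)\big((1-\theta)p+\theta q-z\big)$$
has $N$-norm at most $(1-\mu)\alpha\le(1-t)\alpha$. From \eqref{face} and \eqref{limits} we get $\Lim\|y(\theta,t)-x_k\|=(1-t)\alpha$. As $\{x_k\}$ is an afps, it follows that
$$\Lim\|Sy(\theta,t)-x_k\|_\infty\le(1-t)\alpha.$$
On the other hand, $Sy(\theta,0)$ is an element of $c_0$ which does not depend on $k$. Hence $\Lim\|Sy(\theta,0)-x_k\|_\infty\ge\alpha$, by \eqref{profile}. Therefore
\begin{equation}\label{lower}
\Lim\|Sy(\theta',\nu)-Sy(\theta,0)\|_\infty\ge\nu\alpha\qquad(\theta,\theta'\in[0,1]).
\end{equation}

Assume now that $|\theta'-\theta|=1/(2n)$. We have
$$y(\theta',\nu)-y(\theta,0)=b_l+\nu(x_k-v_j),\qquad b_l=(1-\mu)(\theta'-\theta)(q_l-p_l).$$
By \eqref{profile} and \eqref{aver},
$$\lim_j\lim_k\|b_l+\nu(x_k-v_j)\|_\infty=\max\{\|b_l\|_\infty,\nu\alpha\},$$
and this equals $\nu\alpha=\delta/(2n)$ for large $l$. The iterated $w^*$-limit of the same vectors is $(1-\mu)(\theta'-\theta)(q-p)$, whose $N$-norm is at most $\nu\alpha$. So \eqref{face} and \eqref{limits} give $\Lim\|y(\theta',\nu)-y(\theta,0)\|=\nu\alpha$. Using \eqref{lower}, \eqref{limits} and the nonexpansiveness of $S$, we obtain
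$$F\big(W(\theta',\nu)-W(\theta,0),\nu\alpha\big)\le\Lim\|Sy(\theta',\nu)-Sy(\theta,0)\|\le\nu\alpha.$$
By \eqref{face}, this means that
$$N\big(W(\theta',\nu)-W(\theta,0)\big)\le\delta/(2n).$$

We add these inequalities along the points $(i/(2n),t_i)$, $0\le i\le2n$, where $t_i=0$ for even $i$ and $t_i=\nu$ for odd $i$. This gives $N(W(1,0)-W(0,0))\le\delta$. Finally, $\|y(0,0)-p_l\|$ and $\|y(1,0)-q_l\|$ are at most $\mu\diam(C)$. Hence, by $w^*$-lower semicontinuity and \eqref{equiv},
$$N\Big(\lim_{l,\mathcal U}Sp_l-\lim_{l,\mathcal U}Sq_l\Big)\le\delta+4\mu\diam(C).$$
Since $\mu$ and $\delta$ were arbitrary, the lemma follows.
\end{proof}

As a first application, we find an afps which is asymptotically as close to its $w^*$-limit as a sequence in $c_0$ can be.

\begin{lemma}\label{good}
Every nonexpansive map $T:C\to C$ has an afps $\{x_k\}$ with a profile of the form $(z,d(z))$ and such that $\limsup_k\|x_k-z\|_\infty\le d(z)$.
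\end{lemma}

\begin{proof}
By Zorn's lemma, there is a family $\mathcal F$ of invariant sets which is maximal with respect to the finite intersection property. It is stable under finite intersections, and it contains every invariant set which meets all its members. Since every invariant set contains an afps, there is an ultrafilter $\mathcal V\supset\mathcal F$ on $C$ with $\lim_{x,\mathcal V}\|Tx-x\|=0$. Put
$$z=w^*\text{-}\lim_{x,\mathcal V}x,\qquad\alpha=\lim_m\lim_{x,\mathcal V}\|R_mx\|_\infty.$$
Only countably many scalar limits along $\mathcal V$ are involved. So, given any sequence $\{D_k\}$ in $\mathcal F$, we can pick points $x_k\in D_k$ which form an afps with profile $(z,\alpha)$. By \eqref{profile} and \eqref{limits}, every such afps satisfies
$$\lim_k\|y-x_k\|=r(y):=F\big(y-z,\max\{\|y-z\|_\infty,\alpha\}\big)\qquad(y\in C).$$
In particular, the nonempty sublevel sets of $r$ are invariant.

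If $D\in\mathcal F$, then $z$ is in the $w^*$-closure of $D$, and Lemma~\ref{average} shows that $\inf_Dr=F(0,\alpha)=\alpha$. By maximality, the sets $D_k=\{y\in C:r(y)\le\alpha+1/k\}$ belong to $\mathcal F$. Choose an afps with $x_k\in D_k$ and profile $(z,\alpha)$. Then $\|x_k-z\|_\infty\le r(x_k)\le\alpha+1/k$, so we are done if $\alpha=d(z)$.

Assume that $\alpha>d(z)$. By \eqref{face} and \eqref{equiv},
$$C_0:=\{y\in C:r(y)\le\alpha\}=\{y\in C:N(y-z)\le\alpha\}.$$
This set is nonempty by Lemma~\ref{average}, and so it is invariant. Lemma~\ref{transfer}, applied to constant sequences, shows that $T$ is nonexpansive for $N$ on $C_0$.

Take an afps $\{x_k'\}$ in $C_0$ with some profile $(z_0,\alpha_0)$. Let $\{v_j\}\subset C_0$ be given by Lemma~\ref{average} for $z_0$. For $y\in C_0$ put
$$r_0(y)=\lim_kN(y-x_k')=G\big(y-z_0,\max\{\|y-z_0\|_\infty,\alpha_0\}\big).$$
The nonempty sublevel sets of $r_0$ are invariant, so they are preserved by the maps $J_n$ in \eqref{resolvent}. Hence, for every $n$,
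$$\alpha_0+\psi(J_nv_j-z_0,\alpha_0)\le r_0(J_nv_j)\le r_0(v_j)\longrightarrow\alpha_0\qquad(j\to\infty).$$
By Lemma~\ref{rigid}(a), $\{J_nv_j\}_j$ is $w^*$-convergent to $z_0$.

Fix $n$. Choose $i$ with $\|v_i-z_0\|<d(z_0)+1/n$, and then $m\ge n$ with $\|R_mJ_nv_i\|_\infty<1/n$. By \eqref{aver} and \eqref{limits}, $\lim_j\|v_j-v_i\|=\|z_0-v_i\|$. So there is $j_n\ge n$ such that
$$\|v_{j_n}-v_i\|<d(z_0)+1/n,\qquad\|P_m(J_nv_{j_n}-z_0)\|_\infty<1/n.$$
Put $y_n=J_nv_{j_n}$. As $J_n$ is nonexpansive, $\|R_my_n\|_\infty<d(z_0)+2/n$. Thus
$$|y_n(s)|\le\max\{|z_0(s)|,d(z_0)\}+2/n\qquad(s\in\mathbb N).$$
The sequence $\{y_n\}$ is an afps which is $w^*$-convergent to $z_0$, and the last inequality shows that $\lim_n\|R_ly_n\|_\infty=\|R_lz_0\|_\infty$ for every $l$. So its profile is $(z_0,d(z_0))$.

Now \eqref{profile} and \eqref{limits} give $\lim_n\|y-y_n\|=\|y-z_0\|$ for every $y\in C$. Therefore the nonempty sets $\{y\in C:\|y-z_0\|\le\rho\}$ are invariant, and they are preserved by every $J_n$. We conclude that
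$$\|y_n-z_0\|_\infty\le\|J_nv_{j_n}-z_0\|\le\|v_{j_n}-z_0\|\longrightarrow d(z_0),$$
so $\{y_n\}$ is the required afps.
\end{proof}

The following proposition is the main step. The point $x$ in its statement does not depend on $S$, and this will allow us to treat all the iterates of a map at once.

\begin{proposition}\label{orbit}
Let $\{x_k\}$ be a sequence in $C$ with profile $(z,\alpha)$, where $\alpha=d(z)>0$, and assume that $\limsup_k\|x_k-z\|_\infty\le\alpha$. Then for every $0<\varepsilon<1/3$ there is $x\in C$ such that
$$\|Sx-x\|\le9\varepsilon\diam(C)$$
for every nonexpansive map $S:C\to C$ having $\{x_k\}$ as an afps.
\end{proposition}

\begin{proof}
Let $\{v_j\}$ be given by Lemma~\ref{average} for $z$. Taking as $x$ a term of this sequence with large index, we have
\begin{equation}\label{choice}
N(x-z)<(1+\varepsilon)\alpha,\qquad\psi(x-z,0)<\varepsilon\alpha.
\end{equation}
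Let $S$ be as in the statement.

We first extend $S$ to $K=\co(C\cup\{z\})$. Since $z\notin c_0$, every $y\in K$ can be written in a unique way as $y=u+tz$, with $t\in[0,1]$ and $u\in(1-t)C$. Define
$$Hy=\lim_{l,\mathcal U}S(u+tx_l)\in\ell_\infty.$$
Then $H=S$ on $C$ and $Hz=z$. If $y'=u'+t'z$ is another point of $K$, then $\|y-y'\|_\infty\ge d(y-y')=|t-t'|\alpha$, and \eqref{profile} gives
\begin{equation}\label{same}
\lim_l\|(u+tx_l)-(u'+t'x_l)\|_\infty=\|y-y'\|_\infty.
\end{equation}
From \eqref{limits} and $w^*$-lower semicontinuity we get
\begin{equation}\label{H1}
\|Hy-Hy'\|\le\|y-y'\|\qquad(y,y'\in K).
\end{equation}
As $H(u+tv_j)\in c_0$, this yields $d(H(u+tz))\le t\|z-v_j\|$ for every $j$. Hence
\begin{equation}\label{H2}
d(H(u+tz))\le t\alpha.
\end{equation}

Suppose that $y=u+tz\in K$ satisfies $N(y-z)\le\alpha$. For every $m$ we have $\lim_l\|P_m(u+tx_l-z)\|_\infty\le\alpha$ and
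$$\|R_m(u+tx_l-z)\|_\infty\le\|R_mu\|_\infty+t\|x_l-z\|_\infty+(1-t)\|R_mz\|_\infty.$$
It follows that $\limsup_l\|u+tx_l-z\|_\infty\le\alpha$. So Lemma~\ref{transfer} applies and, together with \eqref{same}, shows that for $y,y'\in K$
\begin{equation}\label{H3}
N(Hy-Hy')\le N(y-y')\quad\text{if }N(y-z)\le\alpha\text{ and }N(y'-z)\le\alpha.
\end{equation}

Put $\kappa=1-3\varepsilon$. For $\theta\in[0,\kappa]$ and $t\in\{\varepsilon,2\varepsilon\}$ define
$$y_j(\theta,t)=\theta x+(1-\theta-t)v_j+tz\in K,\qquad h(\theta,t)=\lim_{j,\mathcal U}Hy_j(\theta,t).$$
The sequence $\{y_j(\theta,t)-z\}$ is $w^*$-convergent to $\theta(x-z)$, and by \eqref{choice}
$$N(\theta(x-z))\le(1-3\varepsilon)(1+\varepsilon)\alpha\le(1-t)\alpha.$$
Hence \eqref{aver} gives $\|y_j(\theta,t)-z\|_\infty\to(1-t)\alpha$. From \eqref{face}, \eqref{limits} and \eqref{choice} we deduce that
\begin{align}
\lim_j\|y_j(\theta,t)-z\|&=(1-t)\alpha,\label{y1}\\
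\lim_jN(y_j(\theta,t)-z)&=(1-t)\alpha+\psi\big(\theta(x-z),(1-t)\alpha\big)<\alpha.\label{y2}
\end{align}
By \eqref{y2}, inequality \eqref{H3} applies to the points $y_j(\theta,t)$ for large $j$. Also, \eqref{H1}, \eqref{H2} and $Hz=z$ give
$$\alpha-\|y_j(\theta,t)-z\|\le d(Hy_j(\theta,t))\le t\alpha.$$
So \eqref{y1} implies that
\begin{equation}\label{exact}
\lim_jd(Hy_j(\theta,t))=t\alpha.
\end{equation}

Let us see that $h(0,\varepsilon)=z$. By \eqref{exact}, $\liminf_j\|Hy_j(0,\varepsilon)-z\|_\infty\ge(1-\varepsilon)\alpha$. Then \eqref{limits}, \eqref{H3} and \eqref{y2} give
$$G\big(h(0,\varepsilon)-z,(1-\varepsilon)\alpha\big)\le\lim_{j,\mathcal U}N(Hy_j(0,\varepsilon)-Hz)\le(1-\varepsilon)\alpha.$$
Thus $\psi(h(0,\varepsilon)-z,(1-\varepsilon)\alpha)=0$, and Lemma~\ref{rigid}(a) applies.

Next we show that $h(\kappa,\varepsilon)$ lies on the line through $x$ and $z$. Put $w=\kappa(x-z)$, and let $n$ be any integer with $\|w\|_\infty\le2n\varepsilon\alpha$. Take $\theta,\theta'\in[0,\kappa]$ with $|\theta'-\theta|=\kappa/(2n)$. The vectors
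$$y_j(\theta',2\varepsilon)-y_j(\theta,\varepsilon)=(\theta'-\theta)x-(\theta'-\theta+\varepsilon)v_j+\varepsilon z$$
are $w^*$-convergent to $\pm w/(2n)$, and their sup norms tend to $\varepsilon\alpha$ by \eqref{aver}. On the other hand, \eqref{exact} gives
$$\liminf_j\|Hy_j(\theta',2\varepsilon)-Hy_j(\theta,\varepsilon)\|_\infty\ge\varepsilon\alpha.$$
Passing to the limit in \eqref{H3} by means of \eqref{limits}, and using that $G$ is increasing in its second variable, we obtain
$$G\big(h(\theta',2\varepsilon)-h(\theta,\varepsilon),\varepsilon\alpha\big)\le G\big(w/(2n),\varepsilon\alpha\big).$$
Subtracting $\varepsilon\alpha$, we get the same inequality for $\psi$. We add these inequalities along the points $(i\kappa/(2n),t_i)$, $0\le i\le2n$, where $t_i=\varepsilon$ for even $i$ and $t_i=2\varepsilon$ for odd $i$. Since $\psi$ is even in its first variable, subadditive and positively homogeneous, and $h(0,\varepsilon)=z$, the result is
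$$\psi\big(h(\kappa,\varepsilon)-z,2n\varepsilon\alpha\big)\le\psi(w,2n\varepsilon\alpha).$$
This holds for all large $n$. By Lemma~\ref{rigid}(b), $h(\kappa,\varepsilon)-z=cw$ for some $c\in[-1,1]$. That is,
$$h(\kappa,\varepsilon)=x+\sigma(z-x),\qquad\text{where }\sigma=1-c\kappa>0.$$

It remains to estimate $\sigma$. We have $y_j(\kappa,\varepsilon)-x=2\varepsilon(v_j-x)+\varepsilon(z-x)$ and $\|z-x\|\le\diam(C)$. Hence \eqref{H1} and $w^*$-lower semicontinuity give
$$\|h(\kappa,\varepsilon)-Sx\|\le3\varepsilon\diam(C).$$
As $x,Sx\in c_0$, it follows that $\sigma\alpha=d(h(\kappa,\varepsilon)-Sx)\le3\varepsilon\diam(C)$. Then, by \eqref{choice},
$$\|h(\kappa,\varepsilon)-x\|\le\sigma N(z-x)\le2\sigma\alpha\le6\varepsilon\diam(C).$$
Adding the last two displayed estimates, we get $\|Sx-x\|\le9\varepsilon\diam(C)$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
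For every $\eta>0$ there is a norm $\|\cdot\|$ on $c_0$ such that
$$\|x\|_\infty\le\|x\|\le(1+\eta)\|x\|_\infty\qquad(x\in c_0)$$
and $(c_0,\|\cdot\|)$ has the fixed point property.
\end{theorem}

\begin{proof}
We may assume that $\eta\le1$. Consider the norm \eqref{norm}, which satisfies the required estimates by \eqref{equiv}. Suppose that $T:C\to C$ is nonexpansive and has no fixed point. We claim that every invariant set $D$ contains an invariant set $D'$ with $\diam(D')\le\frac12\diam(D)$.

Apply Lemma~\ref{good} to the restriction of $T$ to $D$, and let $\{x_k\}$ and $z$ be as in that lemma. If $d(z)=0$, then $\{x_k\}$ converges in norm to $z$, which is then a fixed point of $T$. So $d(z)>0$. Since $\|T^nx_k-x_k\|\le n\|Tx_k-x_k\|$, the sequence $\{x_k\}$ is an afps for every iterate $T^n$. Proposition~\ref{orbit}, applied in $D$ with $\varepsilon=1/36$, gives $x\in D$ such that
$$\|T^nx-x\|\le\tfrac14\diam(D)\qquad\text{for every }n\in\mathbb N.$$
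The set
$$D'=\Big\{y\in D:\limsup_n\|y-T^nx\|\le\tfrac14\diam(D)\Big\}$$
contains $x$, is closed and convex, and satisfies $T(D')\subset D'$. Its diameter is at most $\frac12\diam(D)$, and the claim is proved.

By the claim, there is a decreasing sequence of invariant sets whose diameters tend to $0$. By completeness their intersection is a single point. This point is fixed by $T$, a contradiction.
\end{proof}

The FPP passes to closed subspaces, and every quotient of $c_0$ is isomorphic to a subspace of $c_0$, by a theorem of Johnson and Zippin \cite{JZ}. This gives our first consequence.

\begin{corollary}
Every Banach space isomorphic to a subspace of a quotient of $c_0$ can be equivalently renormed to have the FPP.
\end{corollary}

The second consequence shows that the FPP is compatible with a geometry very far from that of reflexive spaces and of renormings of $\ell_1$, all of which have the Radon--Nikod\'ym property. Recall that a slice of the unit ball is a nonempty intersection of the ball with an open half-space.

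\begin{corollary}\label{slices}
For every $\delta>0$ there is a Banach space with the FPP which has separable dual, is not weakly sequentially complete, and in whose unit ball every convex combination of slices has diameter at least $2-\delta$.
\end{corollary}

\begin{proof}
Consider $(c_0,\|\cdot\|)$, with $\eta$ so small that $\beta=1/(1+\eta)$ satisfies $2\beta\ge2-\delta$. Only the last assertion needs a proof. Let $\sum_{i=1}^m\lambda_iS_i$ be a convex combination of slices of the unit ball, and pick $x_i\in S_i$ with $\|x_i\|=1$. Then $\|x_i\|_\infty\ge\beta$, so $\|x_i\pm\beta e_n\|_\infty\to\|x_i\|_\infty$, and \eqref{limits} gives $\|x_i\pm\beta e_n\|\to1$. Hence, for large $n$, the normalizations of $x_i\pm\beta e_n$ belong to $S_i$ for every $i$. As $\|e_n\|\ge1$, letting $n\to\infty$ shows that $\sum_i\lambda_iS_i$ has diameter at least $2\beta$.
\end{proof}

We close with two questions that our method does not answer.
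\begin{enumerate}
\item Can every separable Banach space, or equivalently $C[0,1]$, be renormed to have the FPP?
\item Is there an equivalent norm on $c_0$ with the FPP such that every slice of its unit ball has diameter exactly $2$?
\end{enumerate}

Concerning the first question, separability cannot be omitted, because of the results on $\ell_\infty$ and $c_0(\Gamma)$ quoted in the introduction. Both of our norms have natural analogues on any separable space, but the proof depends on \eqref{profile} and \eqref{aver}, which are special to the sup norm. Concerning the second one, Corollary~\ref{slices} shows that diameters arbitrarily close to $2$ can be reached.

\end{document}
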